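\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{babel}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
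\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title{The bimeromorphic Kodaira problem for fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every uniruled compact K\"ahler fourfold is bimeromorphic to a K\"ahler
manifold with arbitrarily small projective deformations. Together with recent work on
minimal models, this solves the bimeromorphic Kodaira problem in dimension four.
\end{abstract}

\maketitle

\section{Introduction}

An algebraic approximation of a compact K\"ahler manifold $X$ is a deformation $(X_t)$ of
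$X=X_0$ such that $X_{t_i}$ is projective for some sequence $t_i\to 0$. Such deformations
exist for surfaces by Kodaira \cite{Kod63} and for threefolds by Lin \cite{Lin17}. Voisin
\cite{Voi04} found manifolds without an algebraic approximation in every dimension at least
four. Her first examples are blow-ups of tori, so they leave open the following question:

\begin{problem}[cf.\ \cite{Voi06}]\label{problem}
Let $X$ be a compact K\"ahler manifold. Is $X$ bimeromorphic to a compact K\"ahler manifold
that has an algebraic approximation?
\end{problem}

Voisin \cite{Voi06} gave uniruled counterexamples in every even dimension at least ten. On
the other hand, Hacon and Wang \cite{HW26} recently proved Peternell's conjecture that
minimal K\"ahler varieties have algebraic approximations. Thus the problem now concerns
uniruled manifolds, and the first open dimension is four. We settle this case:

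\begin{theorem}\label{theoremmain}
Problem \ref{problem} has a positive answer if $X$ is uniruled and $\dim X=4$.
\end{theorem}

Adding the results on non-uniruled manifolds from the preprints \cite{Ou25,OAI26,HW26},
none of which is used for Theorem \ref{theoremmain}, we obtain:

\begin{corollary}\label{corollarymain}
Every compact K\"ahler fourfold is bimeromorphic to a compact K\"ahler manifold that has an
algebraic approximation.
\end{corollary}

When the base of the MRC fibration is a surface, our result holds in any dimension:

\begin{theorem}\label{theoremsurface}
Let $X$ be a compact K\"ahler manifold, and let $X\to S$ be a fibration onto a smooth compact
K\"ahler surface whose general fibre is rationally connected. Then $X$ has an algebraic
approximation.
\end{theorem}

For $\dim X=3$ this is due to Lin \cite{Lin17}, after partial results of Schrack
\cite{Sch12}. Algebraic approximations were also known when the algebraic dimension of $X$
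is $\dim X-1$ \cite{Lin18}, and for projectivised sums of three line bundles on a
three-dimensional torus \cite{DEP05}.

In both theorems the base of the fibration has an algebraic approximation, but a given
deformation of the base need not lift to $X$. Over a surface of algebraic dimension zero we
view $X$ as a fibre bundle and make its structure group $H$ as small as possible. All
obstructions are then detected by invariant linear forms on the Lie algebra of $H$, and
they vanish if the deformation preserves the N\'eron--Severi group. In contrast to the
twistor method used by Verbitsky \cite{Ver08} for sheaves on generic K3 surfaces and tori,
no stability condition enters. For a conic bundle over a threefold, we show in the main
cases that a single line bundle on a Galois cover of the base controls the lifting problem.
We then approximate this cover while keeping both the line bundle and the group action.

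The argument for conic bundles changes the bimeromorphic model. It does not decide whether
every uniruled K\"ahler fourfold itself has an algebraic approximation.

\section{Definitions and basic tools}

A fibration is a surjective morphism with connected fibres. It is a conic bundle if its
general fibre is $\PP^1$. We write $\sM(X)$ for the field of meromorphic functions and
$a(X)$ for the algebraic dimension; see \cite{Uen75} for algebraic reductions and
subvarieties of tori. The letter $\Delta$ denotes a polydisc centred at $0$, which we
shrink freely. Formulas involving the contraction $\ctr$ hold up to nonzero universal
constants.

Resolutions of singularities are always functorial \cite{Wlo09}. Hence group actions and
vector fields lift to them, and locally trivial families over $\Delta$ are resolved
simultaneously. The irreducible components of the Douady and cycle spaces of a compact
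K\"ahler manifold are compact \cite{Fuj78}. If a fibration $g\colon B\to Z$ of compact
K\"ahler manifolds is smooth over the complement of a normal crossing divisor, the sheaves
$R^ig_*\sO_B$ are locally free \cite{Tak95}, \cite[Sect.3.2]{Nak02}. We need this only when
$Z$ is a curve or $g$ is elliptic. Finally, if $Z^\circ$ is the complement of a finite set
in a compact complex space $Z$, then for any sheaf $\sF$ the map
\begin{equation}\label{support}
H^i_c(Z^\circ,\sF)\to H^i(Z,\sF)\quad\text{is surjective for $i=1$ and bijective for $i=2$.}
\end{equation}

We call a surjective morphism $f\colon X\to Z$ of compact K\"ahler manifolds
\emph{polarised} if some line bundle on $X$ is ample on a smooth fibre. If moreover $Z$ is
projective, then $X$ is Moishezon, hence projective. A projective surjective morphism
followed by a polarised morphism is polarised.

The next three lemmas are known in substance; compare \cite{BGL22} for the first,
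\cite{CH24} and \cite{HW26} for the second, and Green's density criterion
\cite[Prop.5.20]{Voi03} for the third.

\begin{lemma}\label{lemmatransfer}
\begin{enumerate}[(a)]
\item If a compact K\"ahler manifold $X$ has a deformation in which $X_{t_i}$ has an
algebraic approximation for some sequence $t_i\to0$, then $X$ has an algebraic
approximation.
\item Let $\sY\to\Delta$ be a locally trivial deformation of a compact K\"ahler variety $Y$,
with a fibrewise action of a finite group $G$. If $Y_{t_i}$ is projective for some sequence
$t_i\to 0$, then $Y/G$ is bimeromorphic to a compact K\"ahler manifold that has an algebraic
approximation.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the Kuranishi family is complete at all points near the origin. For
(b), resolve $\sY$ first. The action of the stabiliser of a point can be linearised over
$\Delta$, so $\sY/G\to\Delta$ is locally trivial. Its central fibre is K\"ahler, and its
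resolution is the required family.
\end{proof}

\begin{lemma}\label{lemmaintegration}
Let $f\colon X\to Z$ be a fibration of compact K\"ahler manifolds of relative dimension $d$.
Let $h=\alpha+f^*w\in H^2(X,\Q)$, where $\alpha$ and $w$ are real and $\alpha$ has type
$(1,1)$. If $v:=f_*(h^d)\neq0$, then $\alpha+f^*\beta$ is rational for some real
$(1,1)$-class $\beta$.

In particular $f$ is projective if $f^*\colon H^2(Z,\sO_Z)\to H^2(X,\sO_X)$ is bijective,
for example if the general fibre is rationally connected.
\end{lemma}

\begin{proof}
We have $f_*(h^{d+1})=f_*(\alpha^{d+1})+(d+1)vw$. Therefore
\[
h-\frac{f^*f_*(h^{d+1})}{(d+1)v}=\alpha-\frac{f^*f_*(\alpha^{d+1})}{(d+1)v},
\]
and the left side is rational. For the last statement take $h$ close to a K\"ahler class.
\end{proof}

\begin{lemma}\label{lemmagreen}
Let $\sX\to\Delta$ be a deformation of a compact K\"ahler manifold $X$. Let
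$W\subset N\subset H^2(X,\Q)$ be sub-Hodge structures on every fibre, and let
$\alpha\in N_\R$ have type $(1,1)$ on $X$. Suppose that the classes $\kappa\ctr\alpha$, with
$\kappa$ in the image of the Kodaira--Spencer map, span $N^{0,2}/W^{0,2}$. Then there are
sequences $t_i\to0$ and $h_i\to\alpha$ with $h_i\in N$ and
$h_i\in H^{1,1}(X_{t_i},\R)+W_\R$.
\end{lemma}

\begin{proof}
The projection of $h\in N_\R$ to $N_t^{0,2}/W_t^{0,2}$ is a section of a vector bundle on
$\Delta\times N_\R$. It vanishes at $(0,\alpha)$, where its derivative in $t$ is
$\kappa\mapsto\kappa\ctr\alpha$. By the implicit function theorem its zero set contains the
graph of a continuous map $h\mapsto t(h)$ with $t(\alpha)=0$. Now take $h$ rational.
\end{proof}

We recall the twisting construction, which goes back to Kodaira \cite{Kod63} and is used in
\cite{CHL19,Lin17,Lin18,HW26}. Let $g\colon B\to Z$ be a fibration of compact K\"ahler
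manifolds. Let $\fa$ be a vector bundle on an open set $Z^\circ\subset Z$, with a map
$\fa\to g_*T_{B/Z}$ whose image consists of commuting vector fields. A \emph{twist} is a
$\dbar$-closed $(0,1)$-form $\kappa$ with values in $\fa$ and compact support in $Z^\circ$.
Writing locally $\kappa=\sum v_j\otimes\beta_j$, we get the form
$\sum v_j\otimes g^*\beta_j$ on $B$. It is $\dbar$-closed and has zero bracket with itself,
so it is an integrable Beltrami differential.

Thus a finite-dimensional space of twists defines a deformation $\sB\to Z\times\Delta$ of
$g$ which leaves the fibres of $g$ unchanged. It is trivial locally on $Z$: there
$\kappa=\dbar u$, and the fibrewise flow of $u$ gives a trivialisation. If $\alpha$ is a
$(1,1)$-class, then $\kappa\ctr\alpha$ lies in the first step of the Leray filtration of
$H^2(B,\sO_B)$. Its image in $H^1(Z,R^1g_*\sO_B)$ is the image of $[\kappa]$ under the
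sheaf map
\[
\fa\to R^1g_*\sO_B,\qquad v\mapsto v\ctr\alpha .
\]

\begin{lemma}\label{lemmatwist}
Let $\sB\to Z\times\Delta$ be defined by a space of twists $\kappa$, and let
$N\subset H^2(B,\Q)$ be a sub-Hodge structure on every $B_t$. Suppose that the restriction
of $N$ to a smooth fibre $F$ is spanned by an ample class $h|_F$, where $h\in N$. Set
$\alpha:=h^{1,1}$. If the classes $\kappa\ctr\alpha$ span $N^{0,2}$ modulo $g^*H^{0,2}(Z)$,
then $B_{t_i}\to Z$ is polarised for some sequence $t_i\to0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemmagreen} with $W=N\cap g^*H^2(Z,\Q)$. For large $i$ the class $h_i|_F$
is a positive multiple of $h|_F$. By Lemma \ref{lemmaintegration} it is the restriction of
a rational $(1,1)$-class on $B_{t_i}$.
\end{proof}

\section{Base of algebraic dimension zero}

We will use the following observation. If $a(Z)=0$ and $Q$ is projective, an irreducible
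analytic subset of $Z\times Q$ that dominates $Z$ is a product $Z\times Q'$. Indeed its
fibres define a meromorphic map $Z\dashrightarrow\Chow(Q)$, which must be constant.

\begin{theorem}\label{theoremzero}
Let $f\colon X\to S$ be a polarised morphism from a compact K\"ahler manifold onto a smooth
compact K\"ahler surface with $a(S)=0$. Then $X$ has an algebraic approximation.
\end{theorem}

\begin{proof}
We may assume that $S$ is minimal, so it is a K3 surface or a torus. Let $\sigma\neq 0$ be a
holomorphic $2$-form. The lattice $\NS(S)$ is negative definite, and the finitely many
curves on $S$ form ADE configurations. Their contraction $\bar S$ is a normal surface with
trivial dualising sheaf. We denote by $S^\circ\subset S$ a dense Zariski open set disjoint
from all curves, to be shrunk finitely many times. Note that $\bar S\setminus S^\circ$ is
finite.

{\em Step 1. Reduction of the structure group.}
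We can assume that $f$ is smooth over $S^\circ$, and that a line bundle $L$ on $X$ is very
ample with no higher cohomology on the fibres over $S^\circ$. The sheaf
$\sV:=(f_*L)^{**}$ is a vector bundle on $S$, say of rank $r$. Its frame bundle
$\mathrm{Fr}$ over $S^\circ$ is Zariski open in the projective completion of
$\sV^{\oplus r}$, a compact K\"ahler manifold on which $\GL_r$ acts. Among the irreducible
analytic subsets of this manifold that meet $\mathrm{Fr}$ and dominate $S$, choose $\bar P$
of minimal dimension. Set $P:=\bar P\cap\mathrm{Fr}$. Let $H\subset\GL_r$ be the stabiliser
of $\bar P$, and let $\fh$ be its Lie algebra.

We have $a(\bar P)=0$. Otherwise a prime divisor of $\bar P$ passes through a general point
of $P$. Its image in $S$ has positive dimension and meets $S^\circ$, so it is $S$. This
contradicts minimality.

Next, $H$ is transitive on the general fibre of $P\to S^\circ$. Let $I$ be an irreducible
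component of $P\times_{S^\circ}P$ that dominates $S$, and map it to $S\times\GL_r$ by the
projection and $(u,u')\mapsto u^{-1}u'$. This map extends meromorphically to the
compactifications. By the observation above, its image is dense in a product $S\times H_0$
with $H_0\subset\GL_r$ closed and irreducible. For general $h\in H_0$ the set
$P\cap Ph^{-1}$ therefore dominates $S$, so $h\in H$ by minimality. As $H$ is closed, we get
$H_0\subset H$, which proves the assertion.

After shrinking $S^\circ$, we see that $P$ is a principal $H$-bundle. A frame of $\sV_s$
embeds $X_s$ in $\PP^{r-1}$. The resulting meromorphic map
$\bar P\dashrightarrow\Chow(\PP^{r-1})$ is constant, with value $F$ say. Thus over
$S^\circ$ we have
\[
(X,L)\simeq P\times^H(F,\sO_F(1)).
\]

{\em Step 2. Solving $\dbar$ with compact support.}
An $H$-invariant linear form $\chi\in(\fh^*)^H$ defines a map
$\chi\colon\ad P\to\sO_{S^\circ}$. We claim that every holomorphic map
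$\varphi\colon\ad P\to\sO_{S^\circ}$ of vector bundles arises in this way.

The subspace $u\fh u^{-1}\subset\End\sV_s$ depends meromorphically on $u\in\bar P$, so
$\ad P$ extends to a coherent subsheaf of $\End\sV$. Let $\sH$ be its direct image on
$\bar S$. By normality $\varphi$ extends to a map $\sH\to\sO_{\bar S}$. Hence for each
$\xi\in\fh$ the function $u\mapsto\varphi(u\xi u^{-1})$ is meromorphic on $\bar P$, so it is
a constant $\chi(\xi)$. Replacing $u$ by $uh$ shows that $\chi$ is invariant.

By \eqref{support} and Serre duality on $\bar S$, the dual of
$H^2_c(S^\circ,K_S\otimes\ad P)$ is $\mathrm{Hom}(\sH,\sO_{\bar S})=(\fh^*)^H$.
Consequently, a compactly supported $4$-form $\Psi$ on $S^\circ$ with values in $\ad P$
equals $\sigma\wedge\dbar b$ for a compactly supported $(0,1)$-form $b$ as soon as
\begin{equation}\label{solvable}
\int\chi(\Psi)=0\qquad\text{for all }\chi\in(\fh^*)^H .
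\end{equation}
In the same way, a compactly supported scalar $4$-form of integral zero equals
$\sigma\wedge\dbar a=\sigma\wedge da$ for a compactly supported $(0,1)$-form $a$.

{\em Step 3. Characteristic classes.}
Choose a smooth connection $A$ of type $(1,0)$ on $P$. Its curvature satisfies
$\sigma\wedge\Theta(A)=0$. We claim that for $\chi\in(\fh^*)^H$ the class of the closed form
$\chi(\Theta(A))$ is the restriction of a class $c_\chi\in\NS(S)\otimes\C$.

The set $S\setminus S^\circ$ consists of points and trees of rational curves, so
$H^2(S,\C)\to H^2(S^\circ,\C)$ is onto. Let $c_\chi$ be any lift. The pull-back of
$\chi(\Theta(A))$ to $P$ is the exact form $d\chi(A)$. Hence $c_\chi$ lies in the
complexified kernel of $H^2(S,\Q)\to H^2(P,\Q)$. Let $\tilde P$ be the resolution of
$\bar P$. An element of this kernel pulls back to a combination of divisors contained in
$\tilde P\setminus P$. Since $H^2(S,\Q)\to H^2(\tilde P,\Q)$ is an injective morphism of
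Hodge structures, that element has type $(1,1)$. This proves the claim.

{\em Step 4. A formal deformation.}
Let $\omega$ be a K\"ahler class on $S$, and let $\alpha$ be its orthogonal projection to
$\NS(S)^\perp$. Then $\alpha\cdot\omega=\alpha^2>0$. The classes $\alpha$ and $[\bar\sigma]$
vanish on all curves, so they are represented by closed forms $\alpha_c$ and $\tau$ with
compact support in $S^\circ$. We first construct a formal series
\[
\sigma_t=\sigma+\sum_{k\geq1}t^k\sigma_k,\qquad \sigma_1=\alpha_c+da_1,\qquad
\sigma_k=\lambda_k\tau+da_k\quad(k\geq2),
\]
such that $\sigma_t^2=0$, where $\lambda_k\in\C$ and the $a_k$ have compact support. The
equation at order $k$ is $2\sigma\wedge\sigma_k=-\sum_{0<j<k}\sigma_j\wedge\sigma_{k-j}$.
By Step 2 it can be solved if both sides have the same integral. For $k=1$ this holds since
$\sigma\cdot\alpha=0$, and for $k\geq 2$ it determines $\lambda_k$. All classes $[\sigma_k]$
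are orthogonal to $\NS(S)$.

We now construct $A_t=A+\sum_{k\geq1}t^kb_k$, where the $b_k$ are compactly supported
$(0,1)$-forms with values in $\ad P$, such that
\begin{equation}\label{integrable}
\sigma_t\wedge\Theta(A_t)=0 .
\end{equation}
Suppose that $b_1,\dots,b_{k-1}$ have been chosen so that
$\sigma_t\wedge\Theta(A_t)\equiv t^k\Psi$ modulo $t^{k+1}$. The form $\Psi$ has compact
support. An invariant form $\chi$ vanishes on commutators, so
$\chi(\Theta(A_t))=\chi(\Theta(A))+d\chi(A_t-A)$. By Stokes' theorem and Step 3,
\[
\int\sigma_t\wedge\chi(\Theta(A_t))=\int(\sigma_t-\sigma)\wedge\chi(\Theta(A))
=\sum_{j\geq1}t^j\,[\sigma_j]\cdot c_\chi=0 .
\]
Thus $\Psi$ satisfies \eqref{solvable}. We choose $b_k$ with $\sigma\wedge\dbar b_k=-\Psi$
and continue.

Since $\sigma_t$ is closed and $\sigma_t^2=0$, its kernel is an involutive formal
deformation of $T^{0,1}_S$. Lift this kernel horizontally to $P\times^HF$ by means of $A_t$,
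letting $\fh$ act by holomorphic vector fields, and add $T^{0,1}_F$. Equation
\eqref{integrable} says that the curvature vanishes on $\ker\sigma_t$, so the resulting
distribution is involutive. The same applies to the total space of $L$. At each order the
structures are unchanged over a neighbourhood of $S\setminus S^\circ$, so they extend to
$X$. We obtain compatible deformations of $f\colon X\to S$ and $L$ over the rings
$\C[t]/(t^k)$.

{\em Step 5. An analytic deformation.}
Let $\pi\colon\sX\to\Def(X)$ be the Kuranishi family. Since $X$ is K\"ahler, $R^2\pi_*\sO_\sX$
is locally free and commutes with base change. Let $D\subset\Def(X)$ be the zero space of
its section defined by $c_1(L)$. The morphisms $X_u\to S_v$ with $(u,v)\in D\times\Def(S)$
are represented by an open subspace of a relative Douady space. Step 4 gives a formal arc in
this space through $[f]$. By Artin's theorem \cite{Art68} there is a convergent arc with the
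same tangent vector.

This arc is a family $f_t\colon X_t\to S_t$ over a disc along which $c_1(L)$ keeps type
$(1,1)$, so $f_t$ is polarised for small $t$. The Kodaira--Spencer class $\kappa$ of $(S_t)$
satisfies $\sigma\cdot(\kappa\ctr\omega)=\alpha\cdot\omega\neq0$. By Lemma \ref{lemmagreen}
there are $t_i\to0$ such that $S_{t_i}$ has a rational $(1,1)$-class of positive square.
Then $S_{t_i}$ is projective, and so is $X_{t_i}$.
\end{proof}

\section{Homogeneous fibres}

The next two statements are versions of results of Campana \cite{Cam81} and Fujiki
\cite{Fuj83} on algebraic reductions. We prove the form that we need.

\begin{lemma}\label{lemmamoduli}
Let $f\colon X\to Z$ be a fibration of compact K\"ahler manifolds whose general fibre is
projective. There is a meromorphic map $\varphi\colon X\dashrightarrow Q$ to a projective
variety, holomorphic on a dense Zariski open set $X^\circ$, such that for $x,x'\in X^\circ$
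the equality $\varphi(x)=\varphi(x')$ implies $(X_{f(x)},x)\simeq(X_{f(x')},x')$.
\end{lemma}

\begin{proof}
Let $n=2\dim X+1$. The embeddings $j\colon X_z\to\PP^n$ of smooth fibres form a Zariski open
subset of the relative Douady space of $X\times\PP^n\to Z$. By countability one of its
irreducible components $R$ dominates $Z$. The map
\[
X\times_ZR\to X\times\Chow(\PP^n)\times\PP^n,\qquad (x,j)\mapsto(x,[j(X_z)],j(x))
\]
extends meromorphically to the compactification. So its image $\Gamma^\circ$ is
constructible, with closure $\Gamma\subset X\times M$ for some projective variety $M$. The
fibres $\Gamma_x$ define a meromorphic map $\varphi\colon X\dashrightarrow\Chow(M)$. For
general $x$, the set $\Gamma^\circ_x$ contains a dense Zariski open subset of $\Gamma_x$.
Hence for two such points $\varphi(x)=\varphi(x')$ implies
$\Gamma^\circ_x\cap\Gamma^\circ_{x'}\neq\emptyset$, and this gives the isomorphism.
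\end{proof}

\begin{corollary}\label{corollaryhomogeneous}
Let $f$ be as in Lemma \ref{lemmamoduli}.
\begin{enumerate}[(a)]
\item If $a(Z)=0$, then $f$ is a holomorphic fibre bundle over a dense Zariski open set.
\item Suppose that $f$ is a composition of fibrations of manifolds $X\to B\to Z$, that the
general fibre $B_z$ is a torus, and that no proper analytic subset of $B$ dominates $Z$. Then
for general $z$ the centre of $H^0(X_z,T_{X_z})$ maps onto $H^0(B_z,T_{B_z})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $W\subset Z\times Q$ be the closure of $(f,\varphi)(X^\circ)$. In case (a) it is a
product. Thus the fibres of $f$ over a dense Zariski open set are isomorphic, and the
Fischer--Grauert theorem applies.

For (b), cut $W$ with a linear subspace through a general point to obtain a subvariety $W'$
that dominates $Z$ and is generically finite over it. Its preimage in $X^\circ$ dominates
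$Z$, so by hypothesis it has dense image in $B$. For general $z$ this preimage meets $X_z$
in finitely many fibres of $\varphi$. These lie in countably many orbits of $\Aut^0(X_z)$.
This group acts on $B_z$ by translations, and countably many of its orbits cover a dense
Zariski open subset of $B_z$. So it is transitive on $B_z$. Finally, a connected algebraic
group is generated by its centre and its maximal connected affine subgroup \cite{Ros56},
and the latter acts trivially on a torus.
\end{proof}

\begin{proposition}\label{propositioncurve}
Let $p\colon X\to B$ and $g\colon B\to C$ be fibrations of compact K\"ahler manifolds, where
$C$ is a curve. Suppose that the general fibre of $p$ is rationally connected, that the
general fibre of $g$ is an abelian variety, and that no proper analytic subset of $B$
dominates $C$. Then $X$ has an algebraic approximation.
\end{proposition}

\begin{proof}
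Let $F$ be a general fibre of $g$. By countability some ample class on $F$ keeps type
$(1,1)$, and hence stays ample, under all parallel transports over the smooth locus. Its
monodromy orbit is finite, because it consists of integral ample classes of the same degree
with respect to a K\"ahler class of $B$. By the invariant cycle theorem the sum of this orbit
is $h|_F$ for some $h\in H^2(B,\Q)$.

Set $\alpha:=h^{1,1}$, and let $N\subset H^2(B,\Q)$ be the preimage of $\Q\,h|_F$. Classes in
$N^{0,2}$ vanish on the smooth fibres. As $R^2g_*\sO_B$ is locally free, we get
$N^{0,2}\subset H^1(C,R^1g_*\sO_B)$.

The morphism $p$ is projective by Lemma \ref{lemmaintegration}, so the general fibre of
$f:=g\circ p$ is projective. Let $\fa$ be the centre of $f_*T_{X/C}$, a vector bundle on
$C$. Its sections descend to $B$, since $p_*\sO_X=\sO_B$. By Corollary
\ref{corollaryhomogeneous}(b) and the ampleness of $\alpha|_F$, contraction with $\alpha$ is
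a generically surjective map $\fa\to R^1g_*\sO_B$. On a curve such a map is surjective on
$H^1$.

Choose twists representing a basis of $H^1(C,\fa)$. They define deformations
$X_t\to B_t\to C$. Since $F$ is unchanged, $N$ remains a sub-Hodge structure. By Lemma
\ref{lemmatwist} the manifolds $B_{t_i}$ are projective for some $t_i\to0$. Hodge numbers are
constant, so $H^2(B_t,\sO)\to H^2(X_t,\sO)$ remains bijective. Hence $X_t\to B_t$ is
projective by Lemma \ref{lemmaintegration}, and $X_{t_i}$ is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremsurface}]
The fibration $X\to S$ is projective by Lemma \ref{lemmaintegration}. If $a(S)=2$, then $X$
is projective. If $a(S)=1$, then $S$ has an elliptic fibration without multisections, and
Proposition \ref{propositioncurve} applies. If $a(S)=0$, we use Theorem \ref{theoremzero}.
\end{proof}

\begin{proposition}\label{propositionnonsimple}
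Let $T$ be a three-dimensional torus with $a(T)=0$ that is not simple, and let $G$ be a
finite group of automorphisms of $T$. Let $X$ be a compact K\"ahler fourfold that is a conic
bundle over a model of $T/G$. Then Problem \ref{problem} has a positive answer for $X$.
\end{proposition}

\begin{proof}
A subtorus of dimension two would give an elliptic quotient of $T$. So there is a unique
nonzero proper subtorus $E$, and it is an elliptic curve. We get a fibration
$\bar g\colon T/G\to\bar S:=(T/E)/G$. Neither $T$ nor $T/E$ contains a divisor. Choose smooth
K\"ahler models $X\to B\xrightarrow{g}S$, with $B$ and $S$ dominating $T/G$ and $\bar S$.

By Corollary \ref{corollaryhomogeneous}(a) there is a set $S^\circ$ with finite complement
in $\bar S$, over which $g=\bar g$ is smooth and $X\to S$ is a fibre bundle. Its fibre $F$
is a ruled surface over an elliptic curve. The structure group can be taken to preserve the
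restriction of a K\"ahler class of $X$, so it has finitely many components. It therefore acts
through a finite group on the centre of $H^0(F,T_F)$. By Corollary
\ref{corollaryhomogeneous}(b), this centre contains an invariant line mapping onto the
vector fields of the elliptic curve. The line defines a line bundle $\fa$ of vertical vector
fields on $X$ over $S^\circ$, with $\fa\simeq g_*T_{B/S}$.

Choose $h\in H^2(B,\Q)$ of positive degree on the fibres of $g$. Contraction with $h^{1,1}$
identifies $\fa$ with $R^1g_*\sO_B$ over $S^\circ$. Quotient singularities are rational and
the fibres of $\bar g$ are curves, so
\[
H^2(B,\sO_B)/g^*H^2(S,\sO_S)\simeq H^1(\bar S,R^1\bar g_*\sO_{T/G}).
\]
By \eqref{support} the space $H^1_c(S^\circ,\fa)$ maps onto this quotient. Lemma
\ref{lemmatwist}, with $N=H^2(B,\Q)$, yields deformations $X_t\to B_t\to S$ such that
$B_{t_i}\to S$ is polarised for some $t_i\to0$. As in Proposition \ref{propositioncurve},
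the maps $X_t\to B_t$ are projective. So $X_{t_i}$ has an algebraic approximation by Theorem
\ref{theoremzero}, and Lemma \ref{lemmatransfer}(a) applies.
\end{proof}

\section{Conic bundles}

The threefolds not covered so far will be quotients of the following objects.

\begin{definition}\label{definitionmodel}
A \emph{torus model} is a $G$-equivariant fibration $g\colon B\to Z$. Here $B$ is a smooth
compact K\"ahler threefold that is neither projective nor uniruled, $G$ is a finite group
acting faithfully on $B$, and $Z$ is a projective manifold. We require that
\begin{equation}\tag{$*$}\label{star}
\text{no curve and no surface in $B$ dominates $Z$,}
\end{equation}
and that $g$ is of one of the following types:
\begin{enumerate}
\item[(E)] $Z$ is a surface and $g$ is an elliptic fibration;
\item[(P)] $Z$ is a curve and $g$ is a principal bundle under a non-projective $2$-torus;
\item[(T)] $Z$ is a point and $B$ is a simple torus.
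\end{enumerate}
\end{definition}

Condition \eqref{star} implies $\sM(B)=\sM(Z)$. Since $Z$ is projective, it also implies that
a line bundle on $B$ with a nonzero section on the general fibre $F$ is trivial on $F$.

\begin{lemma}\label{lemmahodge}
In type {\rm (P)}, every Hodge class $c\in H^4(B,\Q)$ satisfies $c\cdot F=0$.
\end{lemma}

\begin{proof}
Otherwise the alternating form $(a,b)\mapsto c\cdot a\cdot b$ on $H^1(B,\Q)$ is nondegenerate
on $H^1(Z,\Q)$. The orthogonal complement is then a sub-Hodge structure that maps
isomorphically onto $H^1(F,\Q)$. It defines a morphism from $B$ to a $2$-torus that is finite
on $F$. The fibres of this morphism are curves dominating $Z$, contrary to \eqref{star}.
\end{proof}

\begin{lemma}\label{lemmamultisection}
Let $g\colon B\to Z$ be a torus model, and let $p\colon Y\to B$ be a conic bundle with $Y$ a
compact K\"ahler manifold. Then some prime divisor of $Y$ dominates $B$.
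\end{lemma}

\begin{proof}
Set $\sA:=(p_*\sO_Y(-K_{Y/B}))^{**}$. Where $p$ is smooth this is a bundle of Lie algebras
$\mathfrak{sl}_2$, so it has rank three and is self-dual. By \eqref{star}, the map $p$ is
smooth outside a finite set in type (T), and smooth over the general fibre $F=B_z$ in the
other types. Thus $\sA|_F$ is reflexive and self-dual in all cases.

{\em Step 1. The sheaf $\sA|_F$ is not stable for some K\"ahler class $\omega$ on $F$.}
By \cite{BS94}, a stable reflexive sheaf with $c_1=0$ on a compact K\"ahler $n$-fold satisfies
$c_2\cdot\omega^{n-2}\geq0$. If equality holds, or if $n=1$, it comes from an irreducible
unitary representation of the fundamental group. On a torus this is impossible in rank
three. This settles type (E). It also settles type (P), because
$2c_2(\sA|_F)=p_*(K_{Y/B}^3)\cdot F=0$ by Lemma \ref{lemmahodge}.

In type (T), stability for all $\omega$ would give $c_2(\sA)\cdot\omega>0$ for all $\omega$.
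Then $c_2(\sA)\in H^4(B,\Q)=H^2(B^\vee,\Q)$ is a nonzero semipositive class on the dual
torus. As $B^\vee$ is simple, this class is ample. So $B$ is projective, a contradiction.

By self-duality it follows that $\sA|_F$ has an invertible subsheaf of nonnegative degree.
Let $M$ be one of maximal degree. It defines a divisor $\Sigma_z\in|-K_{Y_z}-p^*M|$
dominating $F$; in type (T) we take the closure of this divisor over the smooth locus of $p$.
This finishes type (T).

{\em Step 2. Types {\rm (E)} and {\rm (P)}.}
Suppose first that $h^0(Y_z,-2K_{Y_z})>0$ for general $z$. Since $Z$ is projective, $-2K_Y$
then has a nonzero meromorphic section. Its divisor has degree four on the fibres of $p$,
and we are done.

Suppose now that $h^0(Y_z,-2K_{Y_z})=0$ for general $z$. We claim that $\Sigma_z$ is isolated
among the divisors of $Y_z$. Nearby divisors correspond to invertible subsheaves of $\sA|_F$
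of the same degree as $M$. If $\sA|_F$ is unstable, its Harder--Narasimhan filtration is
self-dual, so all three quotients have rank one and $M$ is unique. Assume that $\sA|_F$ is
semistable and has infinitely many invertible subsheaves of degree zero. Each is the
reflexive hull of a Jordan--H\"older factor, so two of them are isomorphic to the same line
bundle $M'$. Then $M'$ occurs at least twice among these hulls, and by self-duality so does
$M'^{-1}$. As the rank is three, $M'^{\otimes2}\simeq\sO_F$. This gives a section of
$-2K_{Y_z}$, a contradiction.

By countability, a single irreducible component of the relative cycle space of $Y\to Z$
contains $\Sigma_z$ for all $z$ in a non-meagre set. This component is compact, and by the
claim it is generically finite over $Z$. Its cycles sweep out a divisor that dominates $B$.
\end{proof}

\begin{lemma}\label{lemmasection}
Let $B\to Z$ be a torus model, and let the compact K\"ahler fourfold $X$ be a conic bundle
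over a model of $B/G$. After replacing $(B,Z,G)$ by another torus model, $X$ is
bimeromorphic to $Y/G$, where $Y\to B$ is a $G$-equivariant conic bundle of compact K\"ahler
manifolds with a meromorphic section.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemmamultisection} to a resolution of the pull-back of $X$ to $B$. By Stein
factorisation we get a normal finite cover $\Sigma\to B$ over which the conic bundle has a
meromorphic section. It suffices to find a torus model that dominates $\Sigma$ and is
bimeromorphic to a Galois cover of $B/G$. Note that \eqref{star} passes to finite covers,
and that the branch divisor of $\Sigma\to B$ does not dominate $Z$.

In type (E), take the Galois closure of $\Sigma\to B/G$. The Stein factorisation of its map
to $Z$ is an equivariant elliptic fibration, and we resolve it equivariantly.

In type (T), the cover $\Sigma\to B$ is \'etale by purity. Its Galois closure over $B/G$ is
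\'etale over $B$, so it is a simple torus.

In type (P), the cover $\Sigma\to B$ is branched along finitely many fibres. Choose a cover
$Z_1\to Z$ that is Galois over $Z/G$, with sufficiently divisible ramification indices over
the corresponding points. Then $B_1:=B\times_ZZ_1$ is Galois over $B/G$. By Abhyankar's
lemma, a normalised component of $\Sigma\times_BB_1$ is \'etale over $B_1$, and so is its
Galois closure $B_2$ over $B/G$. The vertical vector fields lift to $B_2$. They make it a
principal bundle over a curve, under a torus isogenous to $F$.
\end{proof}

Let $g\colon B\to Z$ be a torus model. A $G$-equivariant deformation
$\tilde g\colon\sB\to Z\times\Delta$ of $g$ is \emph{admissible} if $\tilde g$ is isomorphic
to $g\times\mathrm{id}_\Delta$ near every point of $B$. It \emph{preserves} a class
$\ell\in\NS(B)_\Q$ if $\ell$ has type $(1,1)$ on every $B_t$.

By \eqref{star}, a prime divisor $D\subset B$ is a component of $g^{-1}(g(D))$. In an
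admissible deformation it therefore extends to a component $\sD$ of
$\tilde g^{-1}(g(D)\times\Delta)$, which is locally $D\times\Delta$. We extend
$D\mapsto\sD$ additively. This operation commutes with $G$ and with pull-back from $Z$.

The three cases in the next proof are analogous to the three types of ruled surfaces in
Lin's treatment of threefolds \cite{Lin17}.

\begin{proposition}\label{propositionlift}
Let $Y\to B$ be as in the conclusion of Lemma \ref{lemmasection}. There is a class
$\ell\in\NS(B)_\Q$ with $\gamma^*\ell=\pm\ell$ for all $\gamma\in G$ and with the following
property. If some admissible deformation preserving $\ell$ is an algebraic approximation of
$B$, then $Y/G$ is bimeromorphic to a compact K\"ahler manifold that has an algebraic
approximation.
\end{proposition}

\begin{proof}
In each case below, $\ell$ is defined in terms of $Y\to B$ alone. Given an admissible
deformation $\sB$ preserving $\ell$, we construct a locally trivial $G$-equivariant family
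$\sY\to\Delta$, projective over $\sB$, whose central fibre is equivariantly bimeromorphic to
$Y$. Lemma \ref{lemmatransfer}(b) then applies.

We regard sheaves on $\sB$ as germs along $B$, and denote by $\fm$ the ideal of $B$. The
exponential gives an exact sequence $0\to\fm\to\sO_\sB^*\to\sO_B^*\to1$. For a subgroup
$G_0\subset G$, the equivariant cohomology of $\fm$ is $H^i(B,\fm)^{G_0}$. This has two
consequences.
\begin{enumerate}[(i)]
\item A $G_0$-linearised line bundle on $B$ whose first Chern class is preserved extends to
a $G_0$-linearised line bundle on $\sB$. Indeed the line bundle extends by the exponential
sequence and base change for $H^i(B_t,\sO)$, and the equivariant obstruction space injects
into $H^2(B,\fm)$.
\item The $G$-linearised line bundles on $\sB$ with an equivariant trivialisation on $B$ form
the vector space $H^1(B,\fm)^G$. In particular they have square roots.
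\end{enumerate}
Fix a meromorphic section of $p\colon Y\to B$, viewed as a prime divisor, and consider its
$G$-orbit.

{\em 1st case. The orbit has at least three elements.}
Three sections give a bimeromorphic map $Y\dashrightarrow B\times\PP^1$, so
$\sM(Y)=\sM(Z)(x)$. Let $R\to Z$ be an equivariant projective model of this field. Then $Y$
is equivariantly bimeromorphic to the main component of $B\times_ZR$. We set $\ell:=0$ and
let $\sY$ be the main component of $\sB\times_ZR$.

{\em 2nd case. The orbit has two elements $\Sigma_1,\Sigma_2$.}
Set $L_1:=(p_*\sO_Y(\Sigma_1-\Sigma_2))^{**}$, and define $L_2$ symmetrically. The group $G$
acts on $L_1\oplus L_2$, permuting the two summands. The canonical meromorphic sections of
$\sO_Y(\pm(\Sigma_1-\Sigma_2))$ give bimeromorphic maps $x_i$ from $Y$ to the total spaces of
the $L_i$. The product $x_1x_2$ is constant on the general fibre of $p$. So it is a nonzero
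$G$-invariant meromorphic section $\varphi$ of $L_1\otimes L_2$. After tensoring both $L_i$
with an invariant effective divisor, $\varphi$ is holomorphic. Let $D$ be its divisor. Then
$Y$ is equivariantly bimeromorphic to the hypersurface
\[
x_1x_2=\varphi\,x_0^2
\]
in the projective completion of $L_1\oplus L_2$.

Set $\ell:=c_1(L_1)-c_1(L_2)$. As $D$ extends, $c_1(L_1)=(\ell+[D])/2$ is preserved. By (i)
the bundle $L_1$ extends with its linearisation under the stabiliser of $\Sigma_1$. Inducing
up to $G$ gives an equivariant extension $\sL_1\oplus\sL_2$ of $L_1\oplus L_2$. The bundle
$\sL_1\otimes\sL_2(-\sD)$ is equivariantly trivialised on $B$ by $\varphi$. Using (ii),
tensor both $\sL_i$ with the inverse of its square root. Then $\varphi$ extends to an
invariant section $\tilde\varphi$ of $\sL_1\otimes\sL_2$ with divisor $\sD$. We define $\sY$
by $x_1x_2=\tilde\varphi\,x_0^2$. It is locally trivial, since $\sD$ is locally a product and
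a unit can be absorbed into $x_1$.

{\em 3rd case. The section $\Sigma$ is $G$-invariant.}
The reflexive sheaf $\sF:=(p_*\sO_Y(\Sigma))^{**}$ has rank two, and its canonical section
does not vanish in codimension one. So there is an equivariant exact sequence
\[
0\to\sO_B\to\sF\to L^{-1}\otimes\mathcal I_W\to0,
\]
where $L$ is a $G$-linearised line bundle and $\dim W\leq1$. Since $\sF$ has depth at least
two, $W$ has no isolated points. By \eqref{star} we have $\sO_B(-g^*A)\subset\mathcal I_W$
for some invariant effective divisor $A$ on $Z$. (In type (T) the set $W$ is empty and
$A=0$.) Pull the sequence back to $L^{-1}(-g^*A)$ and replace $L$ by $L(g^*A)$. Then $Y$ is
equivariantly bimeromorphic to $\PP(\sE)$, where $\sE$ is the vector bundle defined by an
extension class $e\in H^1(B,L)^G$. If $s$ is the equation of another invariant effective
divisor $A$ on $Z$, replacing $(L,e)$ by $(L(g^*A),se)$ does not change this bimeromorphic
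class.

Set $\ell:=c_1(L)$. We claim that $L$ has a linearised extension $\sL$ such that
$h^1(\tilde g^{-1}(z,t),\sL)$ is constant near $(z,0)$ for general $z$. If $L|_F$ is
nondegenerate or has no cohomology, any extension given by (i) will do. Otherwise $L|_F$ is
the pull-back of a nondegenerate line bundle on a quotient $F/K$, where $K\neq 0$ is a
subtorus. If $K\neq F$, we are in type (P) and $F/K$ is a curve. Then $L|_F$ or its dual has a
nonzero section with zeros, contrary to \eqref{star}. So $L|_F$ is trivial, and $L$ has a
nonzero meromorphic section, with divisor $D$ say. The linearisation is given by a cocycle
with values in $\sM(B)^*=\sM(Z)^*$. The same cocycle linearises $\sL:=\sO_\sB(\sD)$, which is
trivial near the general fibre. This proves the claim.

By Grauert's theorem, the cokernel of $R^1\tilde g_*\sL\to R^1g_*L$ is now a torsion sheaf on
$Z$. Choose $A$ ample and containing its support. The obstruction to extending $s^ke$ lies in
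\[
H^2\bigl(B,\fm\sL(k\tilde g^*A)\bigr)=H^0\bigl(Z\times\{0\},R^2\tilde g_*(\fm\sL)(kA)\bigr),
\]
where the equality holds for $k\gg0$ by relative Serre vanishing. This obstruction is $s^k$
times a section of the above cokernel, so it vanishes for $k\gg0$. Averaging an extension of
$s^ke$ over $G$, we obtain an equivariant vector bundle of rank two on $\sB$. Let $\sY$ be
its projectivisation.
\end{proof}

\section{Deformations of the base}

\begin{proposition}\label{propositionbase}
Every torus model is equivariantly bimeromorphic to a torus model $g\colon B\to Z$ with the
following property. For each $\ell\in\NS(B)_\Q$ with $\gamma^*\ell=\pm\ell$ for all
$\gamma\in G$, some admissible deformation preserving $\ell$ is an algebraic approximation of
$B$.
\end{proposition}

\begin{proof}[Proof in types {\rm (P)} and {\rm (T)}]
We keep the given model. Set $U:=H_1(B,\Q)$ and $\Lambda:=H_1(F,\Q)$. Since $B$ is K\"ahler,
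we have $\Lambda\subset U$ and $U/\Lambda=H_1(Z,\Q)$. Let $J$ be the complex structure on
$U_\R$, and let $V=\Lambda^{1,0}$ be the space of vertical vector fields.

Antiholomorphic $1$-forms on $B$ are closed and $V$-invariant. So every small
$\kappa\in V\otimes\overline{H^0(B,\Omega_B)}$ is an integrable Beltrami differential, for
which $g$ remains a holomorphic submersion. The induced complex structure on $U_\R$ has as
its $(0,1)$-part the graph of $\kappa\colon U^{0,1}\to V$. In this way we obtain exactly the
complex structures near $J$ that preserve $\Lambda_\R$ and induce $J$ on $(U/\Lambda)_\R$.

By the Leray--Hirsch theorem, the class of $\ell$ modulo $g^*H^2(Z,\Q)$ is the same as a
pairing $\ell\colon\Lambda\times U\to\Q$ that is alternating on $\Lambda$. As $\dim Z\leq1$,
the class $\ell$ has type $(1,1)$ if and only if this pairing is invariant under the complex
structure. This means
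\[
\ell(\kappa x,u)+\ell(x,\kappa u)=0\qquad\text{for all }x\in\Lambda^{0,1},\ u\in U^{0,1},
\]
which is a linear condition on $\kappa$. Its $G$-invariant solutions define an admissible
deformation preserving $\ell$.

The map $B_t\to Z\times\Alb(B_t)$ is finite. So it suffices to find, arbitrarily close to
$J$, a polarisable complex structure $J'$ in this family. We will use repeatedly that a
$G$-equivariant exact sequence of rational Hodge structures of weight $-1$ has a real
splitting compatible with $G$ and $J$, and that this splitting is a limit of rational
$G$-equivariant splittings.

{\em 1st case. Type {\rm (P)}, and the pairing is zero.}
Contraction with an invariant K\"ahler class maps $H^1(F,T_F)^G$ onto $H^2(F,\sO_F)^G$, where
$G$ acts through its linear parts. By Lemma \ref{lemmagreen} there are polarisable
$G$-invariant complex structures on $\Lambda_\R$ close to $J$. Let $J'$ be the direct sum of
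such a structure and the given one on $(U/\Lambda)_\R$, with respect to a rational
equivariant splitting as above.

{\em 2nd case. Type {\rm (P)}, and the pairing is zero on $\Lambda\times\Lambda$ but not on
$\Lambda\times U$.}
The pairing is a nonzero morphism of Hodge structures $\Lambda\to H^1(Z,\Q)(1)$. Since $F$
is not projective, its kernel $\Lambda_0$ has rank two. The filtration
$\Lambda_0\subset\Lambda\subset U$ is $G$-stable, and its graded pieces are polarisable. Let
$J'$ be their direct sum with respect to a rational equivariant splitting close to one
compatible with $J$. The pairing factors through $\Lambda/\Lambda_0\times U/\Lambda$, so it
is $J'$-invariant.

{\em 3rd case. Type {\rm (P)}, and the pairing is nonzero on $\Lambda\times\Lambda$.}
By Lemma \ref{lemmahodge} we have $\ell^2\cdot F=0$, so the kernel $\Lambda_0$ of
$\ell|_\Lambda$ has rank two. Choose a complement $\Lambda_1$ of $(\Lambda_0)_\R$ in
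$\Lambda_\R$ that is stable under $G$ and $J$. The form $\ell$ is nondegenerate on
$\Lambda_1$, so $U_\R=\Lambda_1\oplus\Lambda_1^\perp$. Write
$\Lambda_1^\perp=(\Lambda_0)_\R\oplus U_2$ with $U_2$ stable under $G$ and $J$.

Approximate $\Lambda_1$ and $U_2$ by rational $G$-stable subspaces $\Lambda_1'\subset\Lambda$
and $U_2'$. Projecting along $\Lambda_1'$, we can arrange $\ell(\Lambda_1',U_2')=0$. On
$U=\Lambda_0\oplus\Lambda_1'\oplus U_2'$, let $J'$ be the direct sum of the polarisable
structures of $\Lambda_0$, $\Lambda/\Lambda_0$ and $U/\Lambda$. The pairing can be nonzero
only on $\Lambda_0\times U_2'$ and on $\Lambda_1'\times\Lambda_1'$. There it is the induced
pairing of graded pieces, so it is $J'$-invariant.

{\em 4th case. Type {\rm (T)}.}
The space $U\simeq\Q^6$ is a vector space over the division algebra $\End(B)\otimes\Q$. The
dimension of this algebra divides $6$, so it is a field. Hence the linear parts of the
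elements of $G$ are the powers of a root of unity $\zeta$. The field $K:=\Q(\zeta)$ has
degree $1$ or $2$, since in degree $6$ the torus $B$ would be an abelian variety of CM type.

As $B$ is simple, $\ell$ is zero or nondegenerate. Moreover $\zeta^*\ell=\ell$. Indeed $-1$
fixes $\ell$, so $\zeta^*\ell=-\ell\neq0$ forces $\zeta$ to have order four. Both eigenspaces
of $\zeta$ in $V\simeq\C^3$ are then isotropic for the Hermitian form of $\ell$, which
contradicts nondegeneracy.

Diagonalising $\zeta$ and this Hermitian form, we write $U_\R=U_1\oplus U_2\oplus U_3$ as an
$\ell$-orthogonal sum of planes stable under $J$ and $K$. Approximate the $U_i$ successively
by rational $K$-stable planes $U_i'$, each orthogonal to the preceding ones. Transport $J$ by
$K$-linear isomorphisms $U_i\to(U_i')_\R$ close to the identity. The resulting structure $J'$
commutes with $G$. It preserves $\ell$, since any complex structure on a plane preserves any
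alternating form. The corresponding torus is isogenous to a product of elliptic curves.
\end{proof}

\begin{proof}[Proof in type {\rm (E)}]
{\em Step 1. A model with enough vertical vector fields.}
After an equivariant modification, the given fibration $g_0\colon B_0\to Z$ is smooth over the
complement of a normal crossing divisor. Then $R^1g_{0*}\sO_{B_0}$ is invertible and
$R^2g_{0*}\sO_{B_0}=0$. These sheaves are the same for all models over $Z$ with rational
singularities.

Let $A$ be an ample divisor on $Z$. As in \cite[Remark 3.5 and proof of Thm.1.3]{Hor18}, we
run an MMP that contracts only rays on which the nef class $g_0^*A$ vanishes. If some curve
in a fibre is $K$-negative, the cone and contraction theorems for non-uniruled K\"ahler
threefolds \cite[Thm.1.2, Thm.1.3]{HP16} provide such a ray and its contraction. All steps
are defined over $Z$. We end with a terminal K\"ahler threefold $g_1\colon B_1\to Z$ such that
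$K_{B_1}$ is nonnegative on all curves in fibres.

Set $\fa:=g_{1*}T_{B_1/Z}$, and let $\mu\colon\fa\to R^1g_{1*}\sO_{B_1}$ be the contraction
with a $(1,1)$-class of degree one on the general fibre. The map $\mu$ does not depend on
this class, because it does not on the smooth fibres. We claim that $\mu$ is an isomorphism
outside a finite set.

Let $z$ be a general point of a curve $\{z_1=0\}$ in $Z$, where $(z_1,z_2)$ are local
coordinates. Terminal threefold singularities are isolated, so $B_1$ is smooth over $z$. A
general transversal disc has as preimage a relatively minimal elliptic surface. Write
$\mathrm{div}(g_1^*z_1)=mD$, where $m$ is the multiplicity of the fibre. By Kodaira's
canonical bundle formula, a local generator $\eta$ of $g_{1*}K_{B_1}$ has divisor $(m-1)D$.
The form $g_1^*(dz_1\wedge dz_2)$ vanishes along $(m-1)D$. Hence there is a holomorphic
vertical vector field $v$ with $v\ctr\eta=g_1^*(dz_1\wedge dz_2)$. Integration along the
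fibres sends $\mu(v)\wedge\eta$ to the generator $dz_1\wedge dz_2$ of $K_Z$. So $\mu(v)$
generates $R^1g_{1*}\sO_{B_1}$ at $z$, which proves the claim.

Let $Z^\circ$ be a $G$-stable complement of a finite set on which $\mu$ is an isomorphism.
Although $G$ acts only bimeromorphically on $B_1$, the sheaf $\fa|_{Z^\circ}$ is $G$-stable,
because $\mu$ is equivariant on the general fibre. Let $B$ be the resolution of the closure
of the image of $B_1\dashrightarrow\prod_{\gamma\in G}B_1$, $x\mapsto(\gamma x)_\gamma$. Then
$G$ acts biholomorphically on $B$, and $g\colon B\to Z$ is a torus model. The local sections
of $\fa|_{Z^\circ}$ act on this closure, so they lift to vertical vector fields on $B$.

{\em Step 2. Twists that preserve $\ell$.}
We may assume $\ell=c_1(L)$. By \eqref{star} the bundle $L$ has degree zero on the general
fibre. So the map $\fa\to R^1g_*\sO_B$, $v\mapsto v\ctr\ell$, vanishes generically, hence
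identically. The Atiyah sequence of $L$ now gives an exact sequence
\[
0\to\sO_{Z^\circ}\to\tilde\fa\to\fa\to0,
\]
where $\tilde\fa$ consists of the lifts of sections of $\fa$ to infinitesimal automorphisms
of $L$. The bracket on $\tilde\fa$ is $\sO_Z$-bilinear, $\sO_{Z^\circ}$ is central and $\fa$
has rank one. Thus $\tilde\fa$ is commutative.

Let $\delta\colon H^1_c(Z^\circ,\fa)\to H^2_c(Z^\circ,\sO)=H^2(Z,\sO_Z)$ be the connecting
map. We have $g^*\delta(\kappa)=\kappa\ctr\ell$. A twist $\kappa$ with $\delta(\kappa)=0$
lifts to a twist with values in $\tilde\fa$, which deforms $L$ together with $B$. Therefore
any finite-dimensional space of $G$-invariant twists with $\delta(\kappa)=0$ defines an
admissible deformation preserving $\ell$.

{\em Step 3. Projective fibres.}
Consider the morphism of Hodge structures
\[
\Phi\colon H^2(B,\Q)^G\to H^2(Z,\Q),\qquad h\mapsto g_*(h\cup\ell),
\]
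and let $K\subset H^2(B,\Q)^G$ consist of the classes of degree zero on $F$. As $Z$ is
projective, $\Phi(K)$ has a complementary sub-Hodge structure $\Omega$ in $H^2(Z,\Q)$. Set
$N:=\Phi^{-1}(\Omega)$. It remains a sub-Hodge structure in every admissible deformation
preserving $\ell$.

Subtracting an element of $K$ from an invariant class of degree one on $F$, we find $h\in N$
of degree one. Set $\alpha:=h^{1,1}$, and let $u\in N^{0,2}$. Then $u\in K_\C$, so
$\Phi(u)\in(\Phi(K)\cap\Omega)_\C=0$. By Step 1 and \eqref{support} there is a twist $\kappa$
such that
\[
\kappa\ctr\alpha\equiv u \mod g^*H^{0,2}(Z).
\]
Averaging, we can take $\kappa$ to be $G$-invariant. Since $g_*\ell=0$, we get
$g_*((\kappa\ctr\alpha)\cup\ell)=\Phi(u)=0$.

On the other hand $g_*(\kappa\ctr(\alpha\cup\ell))=0$. Indeed, for a holomorphic $2$-form
$\psi$ on $Z$ we have $\kappa\ctr g^*\psi=0$, and $\alpha\wedge\ell\wedge g^*\psi$ vanishes
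because it has type $(4,2)$. The Leibniz rule now gives
\[
\delta(\kappa)=g_*\bigl(\alpha\cup(\kappa\ctr\ell)\bigr)
=-g_*\bigl((\kappa\ctr\alpha)\cup\ell\bigr)=0 .
\]
Let $u$ run through a basis of $N^{0,2}$. By Step 2 the corresponding twists define an
admissible deformation preserving $\ell$. By Lemma \ref{lemmatwist} it is an algebraic
approximation of $B$.
\end{proof}

\section{Fourfolds}

We use the following form of Fujiki's classification \cite{Fuj83}, which incorporates
abundance for K\"ahler threefolds.

\begin{proposition}[{\cite[Prop.1.11]{Lin17}}]\label{propositionclassification}
A non-uniruled compact K\"ahler threefold of algebraic dimension at most one is bimeromorphic
to one of the following, where $G$ is a finite group and $C$ is a smooth projective curve:
\begin{enumerate}[(a)]
\item $T/G$, where $T$ is a torus with $a(T)=0$;
\item $(S\times C)/G$, where $S$ is a K3 surface or a torus with $a(S)=0$, and the action is
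diagonal;
\item a smooth compact K\"ahler threefold with a fibration onto $C$ that has no multisection
and whose general fibre is a torus. If this torus is not projective, the fibration is
bimeromorphic to the quotient by $G$ of an equivariant holomorphic fibre bundle in tori over
a smooth projective curve.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theoremmain}]
After a modification, the MRC fibration is a morphism $p\colon X\to B$ of compact K\"ahler
manifolds. It is projective by Lemma \ref{lemmaintegration}, and $B$ is not uniruled by
\cite{GHS03}. If $B$ is projective, so is $X$. If $\dim B=2$, we apply Theorem
\ref{theoremsurface}. So we may assume that $p$ is a conic bundle over a non-projective
threefold.

If $B$ is bimeromorphic to the quotient of a torus model by its group, we are done. Indeed we
apply Lemma \ref{lemmasection}, pass to the model of Proposition \ref{propositionbase}, and
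use Proposition \ref{propositionlift}. In particular this covers the case $a(B)=2$: the
algebraic reduction is then an elliptic fibration without multisections, which gives a torus
model of type (E). It remains to go through Proposition \ref{propositionclassification}.

{\em Case (a).} If $T$ is not simple, we use Proposition \ref{propositionnonsimple}. If $T$ is
simple, it contains no curves or surfaces, so it is a torus model of type (T).

{\em Case (b).} We can assume that $B$ maps holomorphically to $C/G$ and to a resolution
$S_0$ of $S/G$. The pull-back of an ample line bundle on $C/G$ shows that $B\to S_0$ is
polarised. Hence $X\to S_0$ is polarised, and Theorem \ref{theoremzero} applies.

{\em Case (c).} No surface in $B$ dominates $C$. Indeed a nonzero effective divisor on a torus
has positive Iitaka dimension, so such a surface would give $a(B)\geq2$. Thus \eqref{star}
holds. If the general fibre is projective, we use Proposition \ref{propositioncurve}.

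Otherwise let $\tilde B\to\tilde C$ be the equivariant bundle. It satisfies \eqref{star} and
is bimeromorphic to a K\"ahler manifold, with the same general fibre. Its monodromy preserves a
lattice and a K\"ahler class, so it is finite. After the \'etale base change defined by the
kernel of the monodromy, and the corresponding extension of $G$, the bundle is principal. By
the invariant cycle theorem $\tilde B\to\tilde C\times\Alb(\tilde B)$ is then an immersion,
so $\tilde B$ is K\"ahler. We have obtained a torus model of type (P).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollarymain}]
By Theorem \ref{theoremmain} we may assume that $X$ is not uniruled. Then $K_X$ is
pseudoeffective \cite[Thm.1.1]{Ou25}. Hence $X$ is bimeromorphic to a normal compact K\"ahler
variety with canonical singularities and nef canonical divisor (\cite{OAI26}, see also
\cite[Sect.1]{HW26}). By \cite[Thm.1.2]{HW26} such a variety has a locally trivial algebraic
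approximation over a smooth base. We apply Lemma \ref{lemmatransfer}(b) with $G$ trivial.
\end{proof}

\begin{thebibliography}{CHL19}

\bibitem[Art68]{Art68}
Michael Artin.
\newblock On the solutions of analytic equations.
\newblock {\em Invent. Math.}, 5:277--291, 1968.

\bibitem[BGL22]{BGL22}
Benjamin Bakker, Henri Guenancia, and Christian Lehn.
\newblock Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau
varieties.
\newblock {\em Invent. Math.}, 228:1255--1308, 2022.

\bibitem[BS94]{BS94}
Shigetoshi Bando and Yum-Tong Siu.
\newblock Stable sheaves and Einstein--Hermitian metrics.
\newblock In {\em Geometry and analysis on complex manifolds}, pages 39--50. World
Scientific, 1994.

\bibitem[Cam81]{Cam81}
Fr\'ed\'eric Campana.
\newblock R\'eduction alg\'ebrique d'un morphisme faiblement k\"ahl\'erien propre et
applications.
\newblock {\em Math. Ann.}, 256:157--189, 1981.

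\bibitem[CH24]{CH24}
Beno\^it Claudon and Andreas H\"oring.
\newblock Projectivity criteria for K\"ahler morphisms.
\newblock {\em arXiv preprint}, 2024.

\bibitem[CHL19]{CHL19}
Beno\^it Claudon, Andreas H\"oring, and Hsueh-Yung Lin.
\newblock The fundamental group of compact K\"ahler threefolds.
\newblock {\em Geom. Topol.}, 23:3233--3271, 2019.

\bibitem[DEP05]{DEP05}
Jean-Pierre Demailly, Thomas Eckl, and Thomas Peternell.
\newblock Line bundles on complex tori and a conjecture of Kodaira.
\newblock {\em Comment. Math. Helv.}, 80:229--242, 2005.

\bibitem[Fuj78]{Fuj78}
Akira Fujiki.
\newblock Closedness of the Douady spaces of compact K\"ahler spaces.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 14:1--52, 1978.

\bibitem[Fuj83]{Fuj83}
Akira Fujiki.
\newblock On the structure of compact complex manifolds in $\mathcal C$.
\newblock In {\em Algebraic varieties and analytic varieties}, volume~1 of {\em Adv. Stud.
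Pure Math.}, pages 231--302. North-Holland, 1983.

\bibitem[GHS03]{GHS03}
Tom Graber, Joe Harris, and Jason Starr.
\newblock Families of rationally connected varieties.
\newblock {\em J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem[H\"or18]{Hor18}
Andreas H\"oring.
\newblock Adjoint $(1,1)$-classes on threefolds.
\newblock {\em arXiv preprint}, July 2018.

\bibitem[HP16]{HP16}
Andreas H\"oring and Thomas Peternell.
\newblock Minimal models for K\"ahler threefolds.
\newblock {\em Invent. Math.}, 203:217--264, 2016.

\bibitem[HW26]{HW26}
Christopher Hacon and Pengchao Wang.
\newblock Algebraic approximation of minimal K\"ahler varieties.
\newblock {\em arXiv preprint}, 2612.29544, 2026.

\bibitem[Kod63]{Kod63}
Kunihiko Kodaira.
\newblock On compact analytic surfaces. II, III.
\newblock {\em Ann. of Math. (2)}, 77:563--626 and 78:1--40, 1963.

\bibitem[Lin17]{Lin17}
Hsueh-Yung Lin.
\newblock Algebraic approximations of compact K\"ahler threefolds.
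\newblock arXiv:1710.01083, revised version.

\bibitem[Lin18]{Lin18}
Hsueh-Yung Lin.
\newblock Algebraic approximations of compact K\"ahler manifolds of algebraic codimension~1.
\newblock arXiv:1809.03344.

\bibitem[Nak02]{Nak02}
Noboru Nakayama.
\newblock Global structure of an elliptic fibration.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 38:451--649, 2002.

\bibitem[OAI26]{OAI26}
OpenAI.
\newblock Finite ordinary minimal model programs on compact K\"ahler fourfolds.
\newblock Preprint, github.com/openai/math, September 2026.

\bibitem[Ou25]{Ou25}
Wenhao Ou.
\newblock A characterization of uniruled compact K\"ahler manifolds.
\newblock {\em arXiv preprint}, 2501.18088, 2025.

\bibitem[Ros56]{Ros56}
Maxwell Rosenlicht.
\newblock Some basic theorems on algebraic groups.
\newblock {\em Amer. J. Math.}, 78:401--443, 1956.

\bibitem[Sch12]{Sch12}
Florian Schrack.
\newblock Algebraic approximation of K\"ahler threefolds.
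\newblock {\em Math. Nachr.}, 285:1486--1499, 2012.

\bibitem[Tak95]{Tak95}
Kensho Takegoshi.
\newblock Higher direct images of canonical sheaves tensorized with semi-positive vector
bundles by proper K\"ahler morphisms.
\newblock {\em Math. Ann.}, 303:389--416, 1995.

\bibitem[Uen75]{Uen75}
Kenji Ueno.
\newblock {\em Classification theory of algebraic varieties and compact complex spaces},
volume 439 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1975.

\bibitem[Ver08]{Ver08}
Misha Verbitsky.
\newblock Coherent sheaves on general K3 surfaces and tori.
\newblock {\em Pure Appl. Math. Q.}, 4:651--714, 2008.

\bibitem[Voi03]{Voi03}
Claire Voisin.
\newblock {\em Hodge theory and complex algebraic geometry. II}.
\newblock Cambridge University Press, 2003.

\bibitem[Voi04]{Voi04}
Claire Voisin.
\newblock On the homotopy types of compact K\"ahler and complex projective manifolds.
\newblock {\em Invent. Math.}, 157:329--343, 2004.

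\bibitem[Voi06]{Voi06}
Claire Voisin.
\newblock On the homotopy types of K\"ahler manifolds and the birational Kodaira problem.
\newblock {\em J. Differential Geom.}, 72:43--71, 2006.

\bibitem[W{\l}o09]{Wlo09}
Jaros{\l}aw W{\l}odarczyk.
\newblock Resolution of singularities of analytic spaces.
\newblock In {\em Proceedings of G\"okova Geometry-Topology Conference 2008}, pages 31--63,
2009.

\end{thebibliography}

\end{document}
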